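\documentclass[a4paper,11pt]{article}
\usepackage[sc]{mathpazo}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amsfonts,hyperref,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\overline{\mathbb{Q}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}

\title{A complexity dichotomy for fermionic edge-coloring models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Edge-coloring models with even and odd colors, also called fermionic tensor networks, contain both the Holant problems of counting complexity and Valiant's Pfaffian algorithms. We show that for every finite set of tensors with algebraic entries that is closed under adjoints, with any number of even and odd colors, computing the partition function is either in polynomial time or \#P-hard. The problem is hard when the tensors simulate a nonnegative vertex-coloring model with a block of rank at least two. In all other cases it is solved by a recursion that uses only Pfaffians, matrix products and summation over Mal'tsev relations.
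\end{abstract}

\section{Introduction}
Vertex- and edge-coloring models were brought into graph theory by de la Harpe and Jones \cite{HJ}. Szegedy \cite{Sz} characterized the partition functions of real edge-coloring models by reflection positivity, and Regts \cite{R} determined which vertex-coloring models give such partition functions. Regts and Sevenster \cite{RS} then allowed \emph{odd} colors, which anticommute. The resulting mixed partition functions include the characteristic polynomial. Whistler \cite{W} recently proved that they are exactly the graph parameters of exponentially bounded edge-connection rank. So it is now understood which graph parameters come from models with even and odd colors. In this paper we ask which of these models can be evaluated efficiently.

For vertex-coloring models the answer is known \cite{BG,CCL}, and more generally it is known for counting constraint satisfaction problems \cite{Bu,DR,CC}. Edge-coloring models, under the name Holant problems, have been more resistant. For two even colors there are dichotomies for real tensors \cite{SC}, for sets closed under conjugation \cite{GST} and for complex tensors \cite{LMW}. For more colors the known results concern special families. The most recent ones treat symmetric tensors on three colors \cite{CI} and one real symmetric ternary tensor on four colors \cite{Li}, both with all unary tensors freely available.

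Odd colors add an algorithm of a different nature. Networks of Gaussian tensors, or matchgates, are evaluated by Pfaffians \cite{V1,V2,Br}. These tensors form continuous families of interacting gates, which without signs would be \#P-hard. It is known that adding any non-Gaussian pure fermionic state to the set of \emph{all} matchgates gives universal quantum computation \cite{HJKSY}. But an arbitrary set of tensors may contain Gaussian pieces only in hidden form: in a subspace, in a tensor factor, in half of a two-dimensional space, or under the control of other colors. We know of no earlier classification of arbitrary sets of tensors with odd colors.

We prove such a classification for all finite sets closed under adjoints, with any number of colors of either parity (Theorem \ref{thm:main}). The only hardness result we use is that of Bulatov and Grohe \cite{BG} for nonnegative vertex-coloring models. The main structural point is that a continuous interaction either leads to such a hard model or is generated by operators satisfying the Clifford relations. We do not treat sets that are not closed under adjoints, and we do not show that our criterion is decidable.

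Section \ref{sec:def} contains the definitions and the main theorem. Section \ref{sec:app} derives consequences for matchgates and for edge-reflection positive graph parameters. The proof is in Section \ref{sec:proof}.

\section{Partition functions of fermionic edge-coloring models}\label{sec:def}
Let $\Q\subset\C$ be the field of algebraic numbers. Computations are exact and take place in a fixed number field. Reductions are polynomial-time Turing reductions.

Fix a set $[k]$ of colors, each declared \emph{even} or \emph{odd}. A \emph{tensor} is a function $T:[k]^n\to\Q$ that vanishes on all tuples with an odd number of odd entries. Its \emph{adjoint} is
\[
T^\dagger(i_1,\dots,i_n):=\overline{T(i_n,\dots,i_1)} .
\]
A \emph{network} $N$ over a finite set $\F$ of tensors is a directed multigraph in which each vertex $v$ carries a tensor $T_v\in\F$ of arity $\deg v$ and a linear order of its half-edges $\delta(v)$. Given $\phi:E\to[k]$, list the half-edges with an odd color in two ways: vertex by vertex, and edge by edge with the tail before the head. Let $\varepsilon(\phi)$ be the sign of the permutation relating the two lists. The \emph{partition function}, or \emph{value}, of $N$ is
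\begin{equation}
Z(N):=\sum_{\phi:E\to[k]}\varepsilon(\phi)\prod_{v}T_v\big(\phi(\delta(v))\big).
\end{equation}
It does not depend on the order of the vertices or of the edges. We write $Z(\F)$ for the problem of computing $Z(N)$ from $N$. If all colors are even, this is the Holant problem of $\F$.

To state the criterion we pass to linear algebra. A \emph{type} is a named copy of $\C^{m|n}$, that is, of $\C^{m+n}$ with its Hermitian inner product and with $m$ even and $n$ odd basis vectors. Its parity operator is $P$. Each type $X$ has a \emph{dual} type $X^\vee$, a second copy, paired with $X$ by the form $\beta(e_i\ot e_j)=\delta_{ij}$. A \emph{space} is a tensor product of types. Tensor products are graded: the swap is $x\ot y\mapsto(-1)^{|x||y|}y\ot x$, and $(a\ot b)(x\ot y)=(-1)^{|b||x|}ax\ot by$. A \emph{map} is an even or odd linear map between spaces with entries in $\Q$, and $a^*$ is its Hermitian adjoint.

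A \emph{system} is a set of maps that contains the scalars, identities, parity operators, swaps and pairings of its types, and is closed under composition, tensor products and adjoints. With $\beta$ and $\beta^*$ we can move tensor factors, or \emph{legs}, between domain and codomain. We call this \emph{rereading}. In particular every map can be read as a vector. Networks over a set of maps are defined as above, with edges joining legs of dual types. Reversing an edge amounts to inserting $P$, so every scalar composite of maps is the value of a network, up to known factors for closed circles. If odd maps occur, the order of the vertices affects a sign. Such signs are read off from the permutation, and we do not mention them again.

We identify $X\ot X^\vee$ with $\End(X)$, with inner product $\tr(a^*b)$. Every system contains the multiplication and the ordinary trace of $\End(X)$, the graded transposition $\End(X)\to\End(X^\vee)$, the identification $\End(X)\ot\End(Y)=\End(X\ot Y)$, and the partial trace $\tr_Y(a\ot b)=\tr(b)a$. The \emph{reduced operator} of a vector $T$ on some of its legs is the partial trace of $TT^*$ over the other legs. Its range is the \emph{support} of $T$ on these legs.

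\emph{Majorana operators} on $X$ are odd Hermitian operators $\gamma_1,\dots,\gamma_w$ with $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. Suppose they generate $\End(X)$. Then a nonzero homogeneous vector in $X$ is called \emph{Gaussian} if it is annihilated by a $w/2$-dimensional subspace of their span. On a tensor product we take the Majorana operators of all factors together. On $\C^{1|1}$ the standard choice is the pair of Pauli matrices $\sigma_x,\sigma_y$.

\begin{lemma}[cf.\ \cite{V1,Br}]\label{lem:pf}
Fix finitely many types, each with Majorana operators generating its endomorphisms, such that the vectors $\beta^*$ are Gaussian. Networks of bounded degree whose vertices carry explicitly given Gaussian vectors over a fixed number field can be evaluated in polynomial time.
\end{lemma}
\begin{proof}
Each type is an exterior algebra, or is an odd line, which we embed in $\Lambda(\C)$. Graded tensor products of exterior algebras are exterior algebras. A Gaussian vector is a multiple of $\ell_1\wedge\dots\wedge\ell_r\wedge\exp q$ with $\ell_i$ linear and $q$ quadratic \cite{Ch}. The value of the network is the inner product of two such vectors, one for the vertices and one for the edges. This is a Gaussian Berezin integral in linearly many variables, and hence a Pfaffian.
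\end{proof}

A \emph{label type} of a system is a purely even type $J$, with basis $(u_j)$, such that the identity matrix $J\to J^\vee$ and all vectors $\sum_j u_j^{\ot n}$ belong to the system. A map between label types can serve as the matrix of a vertex-coloring model. A system $\cS$ is \emph{saturated} if it is closed under the following operations.
\begin{enumerate}
\item[(S1)] Given even operators $A_1,\dots,A_r\in\cS$ on a space, add any operator over $\Q$ in the Zariski closure of the semigroup they generate.
\item[(S2)] Given an even orthogonal projection in $\cS$, add any even isometry from a new type onto its range.
\item[(S3)] Given homogeneous vectors with $0\neq T_1\ot T_2\in\cS$, add $T_1$ and $T_2$.
\item[(S4)] Given a label type, add its basis vectors.
\item[(S5)] Add an even unitary $U:X\to Y\ot Z$, with $Y,Z$ new types, provided $\cS$ contains the operators on $X$ and on $X\ot X$ that correspond under $U$ to the parity operator of $Y$ and to the swap of the two factors $Y$.
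\end{enumerate}
Let $V$ be the type with basis $[k]$, so that $\F$ consists of even vectors in tensor powers of $V$. Let $S=\C^{1|1}$ be a spare type. Start from $\F$, the identity matrix $V\to V^\vee$, and all Gaussian vectors over $\Q$ in tensor products of $S$ and $S^\vee$. Apply all possible operations (S1)--(S5), countably many times. The resulting saturated system is denoted by $\cS(\F)$.

\begin{theorem}\label{thm:main}
Let $\F$ be a finite set of tensors that is closed under adjoints. The following are equivalent:
\begin{enumerate}
\item[(i)] in every nonnegative matrix in $\cS(\F)$ between two label types, any two rows are parallel or orthogonal;
\item[(ii)] every even positive definite operator in $\cS(\F)$ on a space $X\ot Y$ that commutes with $P\ot1$ is a tensor product of operators on $X$ and on $Y$.
\end{enumerate}
If they hold, then $Z(\F)$ is solvable in polynomial time. Otherwise $Z(\F)$ is \#P-hard.
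\end{theorem}

We call $\F$ and $\cS(\F)$ \emph{tame} if (i) holds. The parity condition in (ii) is what leaves room for Pfaffians: the Gaussian operator $\exp(\mathrm{i}t\,\gamma\ot\gamma)$ is not a product, but it does not commute with $P\ot1$.

\section{Matchgates and edge-reflection positivity}\label{sec:app}
Our first consequence says that a single hopping gate already forces the whole set to consist of matchgates.

\begin{cor}\label{cor:gate}
Let there be one even and one odd color. Suppose $\F$ is closed under adjoints and contains the operator $B=(3+4\,\sigma_x\ot\sigma_x)(3+4\,\sigma_y\ot\sigma_y)/25$, read as a tensor of arity four. If every nonzero tensor in $\F$ is Gaussian, then $Z(\F)$ is solvable in polynomial time. Otherwise it is \#P-hard.
\end{cor}
\begin{proof}
The first statement is Lemma \ref{lem:pf}. We have $B=\exp(tH)$ with $H=\sigma_x\ot\sigma_x+\sigma_y\ot\sigma_y$ and $e^{\mathrm{i}t}=(3+4\mathrm{i})/5$, which is not a root of unity. So the powers of $B$ are Zariski dense in $\exp(\C H)$, and $\sigma_x,\sigma_y$ are modes of $V$ in the sense of Section \ref{sec:modes}. If $\F$ is tame, Lemma \ref{lem:gauss} shows that its nonzero tensors are Gaussian.
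\end{proof}

Without odd colors, the adjoint of a real tensor is a permutation of it. So Theorem \ref{thm:main} applies in particular to all real Holant problems. In terms of graph parameters this gives the following.

\begin{cor}
Let $p$ be a multiplicative, edge-reflection positive graph parameter with algebraic values. For each $\Delta$, computing $p$ on multigraphs of maximum degree at most $\Delta$ is either in polynomial time or \#P-hard.
\end{cor}
\begin{proof}
By \cite{Sz}, $p$ is the partition function of a real edge-coloring model. Agreement with $p$ on graphs of maximum degree at most $\Delta$ is a system of polynomial equations, with real algebraic coefficients, in the entries of symmetric tensors of arities $0,\dots,\Delta$. It is equivalent to a finite subsystem and has a real solution, so it has a real algebraic solution. Apply Theorem \ref{thm:main} to these tensors.
\end{proof}

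\begin{rem}
A plane graph can be drawn with caps and cups and no crossings. Orienting the edges and ordering the half-edges according to such a drawing makes all signs disappear. So each tame set, with or without odd colors, also gives a polynomial-time algorithm for the ordinary, unsigned partition function on plane graphs, with the tensors attached in the planar order.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Throughout, $\F$ is closed under adjoints and $\cS=\cS(\F)$. We first show that saturation does not make the problem harder, which gives the hardness statement. Then we study tame systems. We attach a size to each type, and evaluate networks by induction on the largest size of an edge.

\subsection{Reductions}
We use the following observation twice.
\begin{equation}\label{eq:open}
\parbox{0.85\textwidth}{The vector computed by a network with open legs in a fixed space $X$ is determined by the values of boundedly many closed networks with one more vertex.}
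\end{equation}
Indeed, this vector lies in the span of the vectors of the system in $X$. It is determined by its inner products with a fixed basis of this span, chosen from the system.

\begin{lemma}\label{lem:red}
For every finite $\F'\subset\cS$, the problem $Z(\F')$ reduces to $Z(\F)$.
\end{lemma}
\begin{proof}
The functional $T^*$ is contraction with $T^\dagger$ along nested edges. So a network over the initial generators and their adjoints is a disjoint union of a network over $\F$ and a network covered by Lemma \ref{lem:pf}. It remains to check that a single operation, together with its adjoint, can be simulated by finitely many maps obtained earlier.

(S1) The value of a network with $n$ copies of the new operator $A$ is $f(A)$, for a homogeneous polynomial $f$ of degree $n$. Let $v(M)$ be the vector of all monomials of degree $n$ in the entries of $M$. Its length $D$ is polynomial in $n$, and $v(A_iM)$ depends linearly on $v(M)$. Start with a list containing the $A_i$. For $M$ in the list, append $A_iM$ whenever $v(A_iM)$ is not in the span of the vectors found so far. This stops after at most $D$ additions. The vectors found span $v(M)$ for all $M$ in the semigroup, and hence also $v(A)$. So $f(A)$ is a computable linear combination of values $f(M)$ for words $M$ of polynomial length.

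(S2) An edge of the new type joins the isometry to its adjoint, which gives back the projection.

(S3) This follows Lin and Wang \cite{LW}. Contraction shows that $T_1\ot T_1^*$ and $T_2\ot T_2^*$ are present already. Define the charge of a network as $\#T_1-\#T_1^*-\#T_2+\#T_2^*$. In a network of charge zero the new vertices can be paired into old ones. The charges of networks with nonzero value form a group $c\mathbb{Z}$, by disjoint unions and adjoints. Fix such a network of charge $c$. If the charge of the input is not in $c\mathbb{Z}$, its value is zero. Otherwise add copies of the fixed network or of its adjoint to make the charge zero.

(S4) As in \cite{BD2}, use the vectors $\sum_ju_j^{\ot 3}$ to merge all copies of each $u_j$ and $u_j^*$ into one. Then apply \eqref{eq:open}.

(S5) The edges of types $Y$ and $Z$ join copies of $U$ to copies of $U^*$. Together they form an operator on $X^{\ot n}$ that is a product of swaps and parity operators of the factors $X$ and $Y$.
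\end{proof}

Bulatov and Grohe \cite{BG} proved that the partition function of a symmetric nonnegative algebraic matrix $B$ is \#P-hard if $B$ has a block of rank at least two. This includes the case that $B_{xx},B_{yy},B_{xy}>0$ and $B_{xx}B_{yy}\ne B_{xy}^2$ for some $x,y$. If $M$ violates (i), then $B=MM^T$ is such a matrix. Hence Lemma \ref{lem:red} gives:
\begin{equation}\label{eq:hard}
\text{if $\F$ is not tame, then $Z(\F)$ is \#P-hard.}
\end{equation}

\subsection{Subalgebras and measurements}
For a positive semidefinite operator $A$ we take powers $A^t$ on its range. So $A^0$ is the range projection and $A^{-1}$ is the pseudo-inverse. A polynomial evaluated at $A^t$ is a combination of real exponentials in $t$. If it vanishes at all positive integers, it vanishes identically. So by (S1), if $A\in\cS$ is even, then $A^t\in\cS$ for all rational $t$, and $\lim A^m\in\cS$ if $\|A\|\le1$. In particular, the range projection and the polar part $M(M^*M)^{-1/2}$ of any $M\in\cS$ lie in $\cS$. By (S2) we may regard the range of any map in $\cS$ as a type.

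A \emph{subalgebra} of $\End(X)$ means a graded unital $*$-subalgebra $\cA$. Let $\cA'$ be its supercommutant, so that $\cA''=\cA$. Its \emph{center} $\cA\cap\cA'$ is even and commutative. If the center is $\C1$, then $\cA$ is a \emph{factor} and $\End(X)=\cA\ot\cA'$. Factors are of two kinds \cite{Wa}. An \emph{even} factor is $\End(Y)\ot1$ for a decomposition $X\cong Y\ot Z$, and its dimension is a square. An \emph{odd} factor is the product of an even one with a Clifford algebra on one generator, and its dimension is twice a square. The tensor product of two odd factors is even.

We call $\cA$ \emph{admissible} if the orthogonal projection $E_\cA$ of $\End(X)$ onto $\cA$ is in $\cS$. A \emph{measurement} on $X$ is an admissible commutative subalgebra of even operators. Its \emph{outcomes} are the ranges of its minimal projections $p_j$.

Let $x=(x_1,\dots,x_n)$ range over tuples of basis indices of some label types. We call $(\psi_x)$ a \emph{family} if $\sum_x\psi_x\ot u_{x_1}\ot\dots\ot u_{x_n}\in\cS$. Families are closed under pointwise composition, tensor products and adjoints, and under identifying, adding and summing out variables. By (S4), each member of a family is in $\cS$.

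\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item[(a)] If $\cA$ is admissible, so are $\cA'$ and the center of $\cA$.
\item[(b)] If $L\subseteq\End(X)$ is the range of a map in $\cS$, contains $1$ and is closed under adjoints, then the algebra it generates is admissible.
\item[(c)] If $\cA$ is an admissible even factor, then $\cS$ contains a unitary $X\to Y\ot Z$ that carries $\cA$ to $\End(Y)\ot1$.
\item[(d)] The minimal projections $(p_j)$ of a measurement form a family.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(a_i)$ be a homogeneous orthonormal basis of $\cA$. Rereading $E_\cA$ gives $\sum_ia_i\ot a_i^*\in\cS$. A sign on the odd terms can be removed by conjugating one factor with $P$.

(a) We obtain the map $x\mapsto\sum_i(-1)^{|a_i||x|}a_ixa_i^*=\sum_i\tilde a_ix\tilde a_i^*$, where $\tilde a=aP^{|a|}$. The $\tilde a_i$ are an orthonormal basis of a $*$-algebra whose ordinary commutant is $\cA'$. So the range of this map is $\cA'$. The projection onto the center is $\lim(E_\cA E_{\cA'}E_\cA)^m$.

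(b) The algebra is the range of the $m$-fold product map on $L$, for large $m$.

(c) The sum $\sum_i a_i\ot a_i^*$ is a multiple of $g=\sum e_{ij}\ot e_{ji}$, which is the swap of the factors $Y$ composed with $P_Y\ot1$. Then $g^2=P_Y\ot P_Y$. So $P_Y\in\cS$ by (S3), and (S5) applies.

(d) Regard the measurement as a type with basis $u_j=p_j/\sqrt{\tr p_j}$. Its multiplication is $u_i\ot u_j\mapsto\delta_{ij}u_j/\sqrt{\tr p_j}$. The polar part of this map and the trace form make it a label type. Powers of the positive part give $u_j\mapsto\sqrt{\tr p_j}\,u_j$, and hence $\sum_jp_j\ot u_j\in\cS$.
\end{proof}

\emph{From now on, until the final proof, $\cS$ is tame.} A relation is \emph{definable} if it is the support of a family of scalars. Definable relations are closed under conjunction and projection, the latter by summing $|f|^2$.

\begin{lemma}\label{lem:family}
Let $(\rho_x)$ be a family of even positive semidefinite operators on a space, with ranges $A_x$. Then the distinct nonzero subspaces among the $A_x$ form a direct sum, and the relation $A_x=A_y\neq0$ is definable.
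\end{lemma}
\begin{proof}
Let $\rho=\sum_x\rho_x$ and $Q_x=\rho^{-1/2}\rho_x\rho^{-1/2}$. The matrix $M_{xy}=\tr(Q_xQ_y)$ is nonnegative and lies in $\cS$. If $M_{xy}\ne0$, then rows $x$ and $y$ are parallel by tameness, so $M_{xy}^2=M_{xx}M_{yy}$. By Cauchy--Schwarz, $Q_x$ and $Q_y$ are then proportional. If $M_{xy}=0$, their ranges are orthogonal. Finally $\rho^{1/2}$ maps the range of $Q_x$ onto $A_x$.
\end{proof}

\subsection{Interactions and modes}\label{sec:modes}
For a space $X$, let $G(X)$ be the largest connected algebraic group of even operators on $X$, defined over $\Q$, all of whose $\Q$-points lie in $\cS$. Let $\g(X)$ be its Lie algebra. Recall that images of irreducible varieties through the identity generate a closed connected group, which is a finite product of these images and their inverses \cite[Section 7.5]{Hu}. Inverses lie in $\cS$ by (S1). This shows that $G(X)$ exists. It also shows that $G(X)$ contains the invertible points of any such image whose $\Q$-points lie in $\cS$. We record the consequences.
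\begin{itemize}
\item $\g(X)$ is closed under adjoints and under conjugation by even invertible elements of $\cS$. It contains $\log g$ for every even positive definite $g\in\cS$.
\item An even linear map $\End(X)\to\End(Y)$ in $\cS$ that sends $1$ to $1$ carries a neighborhood of $1$ in $G(X)$ into $G(Y)$, and carries $\g(X)$ into $\g(Y)$. This applies to tensoring with an identity, normalized partial traces, partial transposition, and compression to a subspace that is a type.
\item Every $\Q$-point in the closure of $G(X)$ in $\End(X)$ lies in $\cS$. Indeed, $G(X)$ is generated by finitely many tori and additive groups. So it has a finitely generated Zariski dense subgroup of $\Q$-points, and (S1) applies.
\end{itemize}

\begin{lemma}\label{lem:even}
If $H\in\g(X\ot Y)$ commutes with $P\ot1$, then $H\in\End(X)\ot1+1\ot\End(Y)$.
\end{lemma}
\begin{proof}
Suppose not. We may take $H$ Hermitian with entries in $\Q$, and subtract its normalized partial traces. Then $H=\sum_ah_a\ot k_a\ne0$, with $h_a,k_a$ even, Hermitian, traceless and nonzero, and with the $k_a$ orthonormal. Let $K$ be the group generated by the unitaries $\exp(\mathrm{i}th_a)$, $t\in\mathbb{R}$. It acts on $R=\End(X)$ by conjugation.

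Fix $n$ and put $Z=\End(R^{\ot n})$, a tensor product of copies of $X$ and $X^\vee$. Let $D_a$ be the infinitesimal action of $h_a$ on $Z$. It is a sum of terms $h_a$ and $-h_a^T$, so $\sum_aD_a\ot k_a\in\g(Z\ot Y)$. For small $t$ the curve
\[
\frac{1}{\dim Y}\tr_Y\exp\Big(t\sum_aD_a\ot k_a\Big)=1+\frac{t^2}{2\dim Y}\sum_aD_a^2+O(t^3)
\]
lies in $G(Z)$. Hence $\Omega=\sum_aD_a^2\in\g(Z)$. The limit of $\exp(-t\Omega)$ as $t\to\infty$ is therefore in $\cS$. It is the projection onto $\bigcap_a\ker D_a$, the commutant of $K$ on $R^{\ot n}$. By Lemma \ref{lem:alg}(a), the decomposition of $R^{\ot n}$ into isotypic components is a measurement.

Let $(p_\lambda)$ and $(q_\nu)$ be these measurements for $n=1$ and $n=2$. The matrix $M_{\lambda\nu}=\tr\big((p_\lambda\ot1)q_\nu\big)$ is in $\cS$ and is nonnegative. Its entry is positive exactly when $\nu$ occurs in $\lambda\ot R$. The trivial representation occurs in $R$, and its row is supported on the $\nu$ that occur in $R$. It is not orthogonal to any row $\lambda$, as both are positive in column $\lambda$. By tameness, every irreducible representation in $R\ot R$ occurs in $R$. But $h_a$ is not scalar, so its largest eigenvalue on $R$ is positive, and on $R\ot R$ it is twice as large. This is a contradiction.
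\end{proof}

A \emph{set of modes} of $X$ is a set $W=\{\gamma_1,\dots,\gamma_w\}$ of Majorana operators over $\Q$ such that
\[
H_W:=\sum_a\gamma_a\ot\gamma_a\in\g(X\ot X).
\]
The union of two anticommuting sets of modes is a set of modes. Modes pass to tensor products, to invariant subspaces that are types, and to a tensor factor on which they act. Their transposes, multiplied by $\mathrm{i}$, are modes of $X^\vee$. Each of $\sigma_x,\sigma_y$ is by itself a mode of $S$.

Let $\Cl(W)$ be the factor generated by $W$, with its basis of monomials $\gamma_I$, and let $\cC=\Cl(W)'$. For $u\in[0,1]$ define the \emph{damping map} on $\End(X)$ by $\Delta_u(\gamma_Ic)=u^{|I|}\gamma_Ic$ for $c\in\cC$. The unitary $e^{tH_W}$ fixes $\cC\ot1$ and rotates $\gamma_a\ot1$ towards $\pm1\ot\gamma_a$ through the angle $2t$. Therefore
\[
\Delta_{\cos2t}(x)=\frac1{\dim X}\tr_2\big(e^{tH_W}(x\ot1)e^{-tH_W}\big),
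\]
and $\Delta_u\in\cS$ for algebraic $u$. In particular $E_\cC=\Delta_0\in\cS$, so $\cC$ and $\Cl(W)$ are admissible. We also have
\begin{equation}\label{eq:mix}
\Delta_u=\prod_a\Big(\frac{1+u}2\,\id+\frac{1-u}2\,\mathrm{Ad}(\gamma_aP)\Big).
\end{equation}
The same formula holds for $\Delta_u\ot\id$, with $P$ the total parity. So these maps preserve positivity and the trace, and $(\Delta_0\ot\id)\tau\ge2^{-w}\tau$ for $\tau\ge0$.

For each type $X$ fix a set of modes $W$ of maximum cardinality $w$, compatibly with duals. We call $\cC_X=\Cl(W)'$ the \emph{core} of $X$, and
\[
s(X):=\dim\cC_X=(\dim X)^2/2^{w}
\]
its \emph{size}. The size determines whether the core is an even or an odd factor.

The next lemma shows where modes come from. Its proof and the following one use the identity, for odd operators $x_a,y_b,h_a,h_b$,
\begin{equation}\label{eq:comm}
\Big[\sum_ax_a\ot h_a\ot1,\ \sum_by_b\ot1\ot h_b\Big]=-\sum_{a,b}(x_ay_b+y_bx_a)\ot h_a\ot h_b .
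\end{equation}
Suppose both sums on the left lie in $\g(X\ot X\ot X)$ and the $h_a$ are linearly independent. Then Lemma \ref{lem:even} implies that every $x_ay_b+y_bx_a$ is a scalar, because the $h_a\ot h_b$ are traceless and independent.

\begin{lemma}\label{lem:slow}
Let $\Psi\in\cS$ be an even operator on $\End(X)$ that commutes with taking adjoints, with $0\le\Psi\le1$ and fixed space $\C1$. If the largest eigenvalue $\lambda<1$ of $\Psi$ is positive, then its eigenspace is spanned by a set of modes.
\end{lemma}
\begin{proof}
Choose homogeneous Hermitian eigenvectors $1,h_1,h_2,\dots$ with eigenvalues $1,\lambda_1,\lambda_2,\dots$ and $\tr(h_ah_b)=\delta_{ab}\dim X$. Reread as an operator on $X\ot X$, the map $(\dim X)\Psi^m$ becomes
\[
g_m=1+\sum_a\pm\lambda_a^m\,h_a\ot h_a,
\]
where the sign depends only on the parity of $h_a$. The Zariski closure of the powers of $\Psi$ is irreducible, since the eigenvalues are nonnegative. It contains their limit, which is reread as the identity. So $g_m\in G(X\ot X)$ for large $m$. Dividing $g_m-1$ by $\lambda^m$ and taking the limit gives $\sum_{\lambda_a=\lambda}\pm h_a\ot h_a\in\g(X\ot X)$.

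Conjugation by $P\ot1$ separates the terms with $h_a$ even from those with $h_a$ odd. The first group is empty by Lemma \ref{lem:even}. By \eqref{eq:comm}, the remaining $h_a$ have scalar anticommutators. With our normalization they are Majorana operators.
\end{proof}

\begin{lemma}\label{lem:gauss}
If a set of modes $W$ generates $\End(X)$, then every nonzero vector $T\in\cS$ in $X$ is Gaussian.
\end{lemma}
\begin{proof}
Let $Q\in\g(X)$. Then $[Q\ot1,H_W]=\sum_a[Q,\gamma_a]\ot\gamma_a$ lies in $\g(X\ot X)$. By \eqref{eq:comm}, the anticommutator of $[Q,\gamma_a]$ and $\gamma_b$ is a scalar for all $a,b$. So $Q$ has degree at most two in the $\gamma_a$.

For rational $0<u<1$, the operator $\rho_u=\Delta_u(TT^*)\in\cS$ is even. It is positive definite, since by \eqref{eq:mix} it dominates a positive multiple of $\Delta_0(TT^*)$, which is a positive scalar. So $\log\rho_u$ has degree at most two, and conjugation by $\rho_u$ preserves the span $L$ of $W$. The pairs $(v,v')\in L\oplus L$ with $v\rho_u=\rho_uv'$ thus form a space of dimension $w$.

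Let $u\to1$. By compactness of the Grassmannian, the pairs with $vTT^*=TT^*v'$ form a space of dimension at least $w$. The two sides of this equation have ranges of opposite parity, so $vT=0$ and $v'^*T=0$. Hence the annihilator of $T$ in $L$ has dimension at least $w/2$.
\end{proof}

\subsection{Minimal cores}
A \emph{state} on $X\ot D$ is an even positive semidefinite $\tau\in\cS$ with $\tr_D\tau=1$. We associate with it
\[
\Phi(x)=\tr_X\big((x\ot1)\tau\big),\qquad\sigma=\Phi(1),\qquad\Psi(x)=\Phi^*\big(\sigma^{-1/2}\Phi(x)\sigma^{-1/2}\big).
\]
These lie in $\cS$. The map $\Psi$ is $\Phi$ followed by the recovery map of Petz \cite{P}, and the next lemma is a graded form of its standard properties.

\begin{lemma}\label{lem:petz}
The map $\Psi$ is even, unital, trace preserving and completely positive, and $0\le\Psi\le1$ as an operator on $\End(X)$. Its range is the support of the vector $\tau\in\End(X)\ot\End(D)$ on the first factor. Its fixed points form an admissible subalgebra. A homogeneous fixed point $x$ satisfies
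\begin{equation}\label{eq:move}
(x\ot1)\tau=\big(1\ot\Phi(x)\sigma^{-1}\big)\tau,
\end{equation}
and if $x$ is Hermitian, then $\|\Phi(x)\|_1\ge\|x\|_1$ in trace norm.
\end{lemma}
\begin{proof}
Clearly $\Psi\ge0$, and its range is $(\ker\Phi)^\perp$, which is the stated support. Identify $X\ot D$ with the ungraded tensor product in such a way that $1\ot d$ acts as usual and $x\ot1$ acts as $x\ot P^{|x|}$. Write $\tau$ as a sum of operators $K_iK_i^*$ for vectors $K_i$, and from now on view each $K_i$ as a matrix with rows indexed by $X$. Then $\sum_iK_iK_i^*=1$ and $\Phi(x)=P^{|x|}(\sum_iK_i^*xK_i)^T$. The factor $P^{|x|}$ cancels in $\Psi$. With $\varsigma=\sum_iK_i^*K_i$ we get
\[
\Psi(x)=\sum_{i,j}R_{ij}xR_{ij}^*,\qquad R_{ij}=K_i\varsigma^{-1/2}K_j^* .
\]
So $\Psi$ is completely positive, unital and trace preserving, and
\[
\langle x,x-\Psi x\rangle=\tfrac12\sum_{i,j}\|[R_{ij},x]\|^2 .
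\]
Thus $\Psi\le1$, and its fixed points form the commutant of the $R_{ij}$. The projection onto them is $\lim\Psi^m\in\cS$.

The square of the block matrix $(R_{ij})$ is $(K_iK_j^*)$, so a fixed point $x$ commutes with all $K_iK_j^*$. Then $xK_j=K_j(\sum_iK_i^*xK_i)\varsigma^{-1}$ for all $j$. Hence $(x\ot1)\tau=(1\ot d)\tau$ for some $d$, also in the graded sense. Taking $\tr_X$ gives $d\sigma=\Phi(x)$, which proves \eqref{eq:move}. Finally, $x=\Psi(x)$ is obtained from $\sum_iK_i^*xK_i$ by a positive map that does not increase the trace. This gives the inequality.
\end{proof}

We will use that $\Psi\ot\id$ preserves positivity also for the graded tensor product. To see this, take homogeneous Kraus operators $r$ for $\Psi$. Then $(rP^{|r|}\ot1)(P\ot P)^{|r|}$ are Kraus operators for $\Psi\ot\id$.

Call the core $\cC$ of $X$ \emph{minimal} if $\cC\ne\C1$ and no admissible subalgebra lies strictly between $\C1$ and $\cC$. A state on $X\ot D$ is \emph{blind} if $\Phi$ vanishes on the traceless elements of $\cC$. For a state with several legs besides $X$, a set of these legs is blind if tracing out the others gives a blind state. This is the language of quantum secret sharing \cite{CGL}, with the core as the secret.

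\begin{lemma}\label{lem:gap}
Let $\cC$ be minimal. If a state on $X\ot D$ is not blind, then $\Psi$ fixes every element of $\cC$. In particular, the blind states and the other states on $X\ot D$ have disjoint closures.
\end{lemma}
\begin{proof}
The fixed points of $\tilde\Psi=E_\cC\Psi E_\cC$ are the fixed points of $\Psi$ in $\cC$. They form an admissible subalgebra, so they are $\cC$ or $\C1$. Suppose they are $\C1$. If $\tilde\Psi$ had an eigenvalue in $(0,1)$, Lemma \ref{lem:slow} would give modes in $\cC$. These would enlarge $W$, contrary to its choice. So $\langle x,\Psi x\rangle=0$, and hence $\Phi(x)=0$, for all traceless $x\in\cC$. That is, the state is blind.

For the last statement, fix a nonzero homogeneous traceless Hermitian $x\in\cC$. By Lemma \ref{lem:petz}, $\|\Phi(x)\|_1$ is zero for blind states and at least $\|x\|_1$ for all others.
\end{proof}

Consequently, blindness is constant along any continuous path of operators that are states at all rational parameters.

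A type with minimal core is a \emph{Pauli type} if its core, regarded as a space, has a measurement with one-dimensional outcomes. Otherwise it is a \emph{wire type}. Both notions are invariant under duality. The model for a Pauli type is a qubit with its Bell measurement, whose exceptional role for two colors was observed in \cite{SC}.

\begin{lemma}\label{lem:pauli}
Let $X$ have a minimal core. Suppose there is a state on $X\ot C\ot D$ for which $C$ and $D$ are blind, but $C\ot D$ is not. Then $X$ is a Pauli type.
\end{lemma}
\begin{proof}
Replace the state $\tau$ by $(E_\cC\ot\id)\tau$. Restrict $C$ and $D$ to the ranges of its partial traces $\rho_C$ and $\rho_D$ on these spaces. By Lemma \ref{lem:gap}, the map
\[
N:\cC\to\End(C)\ot\End(D),\qquad N(x)=\tr_X(x\tau),
\]
is injective.

\emph{Step 1: orthogonal supports.} As $C$ is blind, $\tr_D\tau$ is a multiple of $1\ot\rho_C$. So $\rho_C^{-t}\tau\rho_C^{-t}$ is a multiple of a state for rational $t$. Along this path $D$ stays blind. Let $\tau'$ be the state at $t=1/2$, and let $N'$ be the corresponding map. Then $N'(1)$ is a multiple of a state on $C\ot D$. Let $\Psi_C$ be its map on $\End(C)$ from Lemma \ref{lem:petz}, with range $L$ and fixed algebra $\cA$.

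By \eqref{eq:move}, each $a\in\cA$ satisfies $aN'(1)=d'N'(1)$ for some $d'\in\End(D)$. As $N'(1)=\tr_X\tau'$, it follows that $a\tau'=d'\tau'$. For homogeneous traceless $x\in\cC$ and $d\in\End(D)$ we then have
\[
\tr(x\,d\,a\,\tau')=\tr(x\,d\,d'\,\tau')=0,
\]
since $D$ is blind. So applying $E_\cA$ to the leg $C$ of $\tau'$ gives a state for which $C\ot D$ is blind. This state is the limit of the states obtained by applying $\Psi_C^m$ instead. By Lemma \ref{lem:gap}, these too are blind for large $m$. Thus $(\Psi_C^m\ot\id)N'(x)=0$ for traceless $x$. Hence the support of $N'(x)$ on the first factor lies in $\ker\Psi_C=L^\perp$, while that of $N'(1)$ is $L$.

\emph{Step 2: a measurement.} The same argument applies with $C$ and $D$ exchanged. Supports on one factor are not affected by invertible maps on the other. So let $N''(x)$ be $N(x)$ multiplied on both sides by $\rho_C^{-1/2}\ot\rho_D^{-1/2}$, and let $\pi$ be the orthogonal projection of $\cC$ onto $\C1$. There are even orthogonal projections $q$ on $\End(C)$ and $q'$ on $\End(D)$ with
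\[
(q\ot1)N''=N''\pi=(1\ot q')N''.
\]
Then $N''^*N''\pi$ is Hermitian, so $\pi$ commutes with $N''^*N''$. The same equations therefore hold for the polar part $U$ of $N''$, which is an isometry.

Consider the operators $U^*(b\ot1)U$ on $\cC$, for $b\in\End(\End(C))$. By Lemma \ref{lem:alg}(b) they generate an admissible algebra. The first equation shows that $\pi$ is one of these operators. The second shows that $\pi$ commutes with all of them. So the center of this algebra is a measurement on $\cC$, with outcomes $E_0=\C1,E_1,\dots,E_r$, say.

\emph{Step 3: the outcomes are lines.} The subspaces $A_{ij}=\mathrm{span}(E_i^*E_j)$ of $\cC$ are the ranges of a family of maps, obtained by composing the measurement and its transpose with the multiplication. So Lemma \ref{lem:family} applies to them. The subspaces $A_{0j}=E_j$ already span $\cC$, so every nonzero $A_{ij}$ is one of the $E_l$. Now $A_{ii}$ contains elements $e^*e$ of positive trace, so $A_{ii}=E_0$. Thus $e^*e'$ is a scalar for all $e,e'\in E_i$. Every nonzero $e\in E_i$ is then a multiple of a unitary, and $E_i=\C e$.
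\end{proof}

\begin{lemma}\label{lem:wire}
Let $X$ be a wire type of size $s$, with core $\cC$. Let $T\in\cS$ be a vector in $X\ot Y_1\ot\dots\ot Y_r$, where all $Y_i$ have size at most $s$. Suppose that $E_\cC(\rho)$ is invertible, where $\rho$ is the reduced operator of $T$ on $X$. Then there is a leg $Y_i$ of size $s$ such that for each $c\in\cC$ there is $c'\in\cC_{Y_i}$ with $cT=c'T$.
\end{lemma}
\begin{proof}
Multiplying $T$ by $E_\cC(\rho)^{-1/2}\in\cC$, we may assume that $E_\cC(\rho)=1$. Regard $\Cl(W)\subseteq X\ot X^\vee$ as a type $Y_0$. It has dimension $2^w$ and is invariant under the $2w$ modes of $X\ot X^\vee$, which act by left and right multiplication. So $s(Y_0)=1$.

Rereading $E_{\Cl(W)}$ gives a vector $T'=\sum_I\pm\gamma_IT\ot\gamma_I$ in $\cS$, with an extra leg $Y_0$. Rescale it so that $\tr_{Y_0}T'T'^*=(E_\cC\ot\id)TT^*$, which is possible by \eqref{eq:mix}. Then $T'T'^*$ is a state. Its map $\Phi$ is injective, since $T'$ has full support on $X$. So the set of all legs $Y_0,\dots,Y_r$ is not blind, while the empty set is blind. Take a minimal set that is not blind. By Lemma \ref{lem:pauli} it consists of a single leg $Y_i$.

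Let $\tau$ be the corresponding state on $X\ot Y_i$. Apply the damping map $\Delta_u$ of $Y_i$ and let $u$ go from $1$ to $0$. By Lemma \ref{lem:gap}, the final state $\tilde\tau=(\id\ot E_{\cC_{Y_i}})\tau$ is not blind. So its map $\Phi$ sends $\cC$ injectively into $\cC_{Y_i}$. Hence $s(Y_i)\ge s>1$, and so $i\ne0$ and $s(Y_i)=s$. By \eqref{eq:move} we have $c\tilde\tau=c'\tilde\tau$ with $c'=\Phi(c)\sigma^{-1}\in\cC_{Y_i}$. By \eqref{eq:mix}, $\tilde\tau$ dominates a positive multiple of the reduced operator of $T$ on $X\ot Y_i$. So $cT=c'T$.
\end{proof}

\subsection{Summing over outcomes}
Call a set $\cY$ of types, closed under duals, \emph{easy} if the following holds. For every finite subset of $\cY$, every degree bound and every number field $K$, there is a polynomial-time algorithm that evaluates networks with these edge types and this degree bound. Here the vertices carry arbitrary vectors of $\cS$ with entries in $K$, given explicitly in the input. The algorithm may use finitely many fixed maps from $\cS$. We enlarge $K$ to contain their entries and to be closed under conjugation.

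In this subsection we show that measurements preserve easiness. The summation method is that of Dyer and Richerby \cite{DR} and Cai and Chen \cite{CC}, applied to a function that is given by an oracle.

Fix finitely many label types. There are ternary operations $m$ on their index sets, with $m(a,b,b)=a$ and $m(a,a,b)=b$, that preserve all definable relations. We recall the standard argument. Take one coordinate for each triple $(a,b,c)$ of indices of the same type, so that tuples are systems of ternary operations. Let $R$ be the smallest definable relation containing the three coordinate projections. By minimality, each member of $R$ preserves all definable relations. View $R$ as a $0$--$1$ matrix, with rows indexed by its restrictions to the coordinates $(a,b,b)$ and columns by its restrictions to the coordinates $(a,a,b)$. By tameness, rows that meet are equal. The three projections give the entries $(a;a)$, $(b;a)$ and $(b;b)$. So $(a;b)$ is an entry too, and it comes from the required $m$.

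Call a relation \emph{closed} if $m$ preserves it. A \emph{fork} of a closed relation $R$ of arity $n$ is a triple $(i,a,b)$ for which two tuples of $R$ agree before position $i$ and have entries $a$ and $b$ at position $i$. We allow $a=b$. A \emph{frame} of $R$ is a subset of size $O(n)$ that contains such a pair for each fork. Bulatov and Dalmau \cite{BD1} showed that a frame generates $R$ under $m$. They also showed that from a frame one can compute in polynomial time a frame of the set of tuples in $R$ with a given prefix. In particular, membership in $R$ can be tested.

\begin{lemma}\label{lem:cut}
Suppose we are given a frame of $R$ and a polynomial-time computable function $\kappa$ on $R$ with boundedly many values, such that the relation $\kappa(x)=\kappa(y)$ is closed. Then we can find all values of $\kappa$, each with a witness, in polynomial time. We can also compute a frame of any union $R'$ of fibers of $\kappa$ that is closed. Each single fiber is closed.
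\end{lemma}
\begin{proof}
Fibers are closed because $m(x,x,x)=x$. Let a closed subset of $R$ be given by a frame, and fix $i$. The pair $(x_i,\kappa(x))$ for $x=m(x',x'',x''')$ depends only on the three pairs for $x',x'',x'''$. So we find all pairs that occur, with witnesses, by applying $m$ to the frame and to earlier witnesses until no new pair appears.

For each $(i,a)$, use this to find some $x\in R'$ with $x_i=a$, if there is one. Fix the prefix of $x$ of length $i-1$. In the same way find, for each possible $b$, a tuple of $R'$ with this prefix and with entry $b$ at position $i$. This finds every fork of $R'$: if $y,z\in R'$ witness $(i,a,b)$, then so do $x$ and $m(x,y,z)$.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $\cY$ be easy. Add to $\cY$ all types that have a measurement whose outcomes are types in $\cY$, and their duals. The resulting set is easy.
\end{lemma}
\begin{proof}
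Fix one such measurement for each new type in use. Let $n$ be the number of edges of new types, and let $x$ assign an outcome to each of them. Insert the corresponding projections at both ends of these edges, and call the value $F(x)$. Then $F$ is a family and $Z(N)=\sum_xF(x)$. For fixed $x$ all edges may be taken to have types in $\cY$, so $F(x)$ is computable in polynomial time.

\emph{Step 1: a frame for the support of $F$.} Order all edges of $N$. Let $\psi_t(x)$ be the vector obtained from the tensor product of all vertices, with the projections applied, by contracting the first $t$ edges. The relation $R_t=\{x\mid\psi_t(x)\neq0\}$ is definable, as the support of $\|\psi_t(x)\|^2$. The relation $R_0$ is a conjunction of definable relations of bounded arity. We obtain its frame from that of the full product by applying Lemma \ref{lem:cut} once for each vertex.

Suppose we have a frame of $R_t$. For $x\in R_t$ let $\kappa(x)$ be the support of $\psi_t(x)$ on the two legs of edge $t+1$. It is the range of a reduced operator, which is computed by a network over $\cY$ with four open legs. So it is computable, by \eqref{eq:open}. By Lemma \ref{lem:family}, $\kappa$ satisfies the hypotheses of Lemma \ref{lem:cut}. Moreover, $x\in R_{t+1}$ if and only if the contraction of edge $t+1$ does not vanish on $\kappa(x)$. So we obtain a frame of $R_{t+1}$. The last of these relations is the support of $F$.

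\emph{Step 2: the sum.} Let $F_t(x_1,\dots,x_t)$ be the sum of $F$ over the remaining variables. Suppose we can evaluate $F_t$ and have a frame of its support. Deleting the last coordinate gives a frame of the set $R$ of those $y$ for which the row $(F_t(y,a))_a$ is nonzero. Let $\kappa(y)$ be the line spanned by this row. Lemmas \ref{lem:family} and \ref{lem:cut} apply again.

For each fiber of $\kappa$ we compute a frame, a witness $y^\kappa$, an index $a_\kappa$ with $F_t(y^\kappa,a_\kappa)\neq0$, and the number $r_\kappa=F_{t-1}(y^\kappa)/F_t(y^\kappa,a_\kappa)$. On this fiber,
\[
F_{t-1}(y)=r_\kappa F_t(y,a_\kappa).
\]
The support of $F_{t-1}$ is definable, and it is the union of the fibers with $r_\kappa\neq0$. So we obtain its frame. To evaluate $F_{t-1}(y)$ we find the fiber of $y$ by membership tests and then evaluate $F_t$ \emph{once}.

Hence each evaluation of an $F_t$ costs polynomial time and one evaluation of $F$. All numbers that occur are partial sums of $F$ or ratios of two of them, so they have polynomial bit size. We finish with $F_0=Z(N)$.
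\end{proof}

\subsection{The algorithm}
Fix $s>1$, and let $\cY_{<s}$ be the set of types of size less than $s$. Let $\cY_s$ consist of $\cY_{<s}$ and the wire types of size $s$.

We need a way to split a type $X$ along an admissible factor $\cA\subseteq\cC_X$. If $\cA$ is even, Lemma \ref{lem:alg}(c) gives a unitary $X\to X_1\ot X_2$ with $\cA=\End(X_1)$. If $\cA$ is odd, we use the spare type. The factor $\cA\ot\Cl(\sigma_x)$ on $X\ot S$ is even and admissible, and gives a unitary $X\ot S\to X_1\ot X_2$. Here $\sigma_x$ is a mode of $X_1$ and $\sigma_y$ is a mode of $X_2$. In both cases the modes of $X$ pass to $X_2$. Therefore
\begin{equation}\label{eq:split}
s(X_1)\le\dim\cA,\qquad s(X_2)\le s(X)/\dim\cA .
\end{equation}
To split an edge we apply this unitary at one end and its inverse transpose at the other. In the odd case we first add a parallel edge of type $S$. Unless stated otherwise, both its ends are closed by the even basis vector $e_0$, which does not change the value.

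\begin{lemma}\label{lem:stepwire}
If $\cY_{<s}$ is easy, then so is $\cY_s$.
\end{lemma}
\begin{proof}
We may assume that no vertex carries the zero vector. Split each edge of a wire type $X$ of size $s$ along its whole core $\cC$. Then $X_2$ has size one, and we must remove the edges of type $X_1$. In the odd case we decide below how the $S$-edges are closed. At each vertex we treat the legs of size $s$ one after another. Let $T$ be the current vector, let $X$ be such a leg, and let $\rho$ be the reduced operator on it.

\emph{Case 1: $E_\cC(\rho)$ is singular.} Its range projection $\pi\neq1$ lies in $\cC$ and in $\cS$, and $\pi T=T$ by \eqref{eq:mix}. By compactness of the Grassmannians, there is a fixed finite list of such projections $\pi_i$ so that every such $\pi$ has $\|\pi-\pi_i\|<1$ for some $i$. Let $\iota_i:X^{(i)}\to X$ be an isometry in $\cS$ onto the range of $\pi_i$. The type $X^{(i)}$ inherits the modes of $X$, so its size is less than $s$.

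By computing ranks we find $i$ such that $\iota=\pi\iota_i$ is injective with the same range as $\pi$. Then $T=\iota T'$ with $T'=(\iota^*\iota)^{-1}\iota^*T\in\cS$. We replace $T$ by $T'$ and a new \emph{end vertex}. The end vertex consists of $\iota$, the vector $e_0$ in the odd case, and the splitting unitary. It has three legs, exactly one of which has type $X_1$.

\emph{Case 2: $E_\cC(\rho)$ is invertible.} Let $Y$ be the leg given by Lemma \ref{lem:wire}. It has size $s$, so it is a wire type and is split in the same way. In the odd case we join the two $S$-legs at $X$ and $Y$ by $\omega=e_0\ot e_0+\zeta e_1\ot e_1$. Here $\zeta$ is a fourth root of unity, chosen so that the spare mode in $X_1$ acts on $\omega$ as a multiple of the spare mode in $Y_1$. Such a $\zeta$ exists and is determined up to sign.

Let $T^+$ be the resulting vector after splitting. For every $a\in\End(X_1)$ there is $a'\in\End(Y_1)$ with $aT^+=a'T^+$, since this holds for generators. Also $\dim X_1=\dim Y_1$. We claim that the support $\Sigma$ of $T^+$ on $X_1\ot Y_1$ is a line. Let $\psi\in\Sigma$ be nonzero and homogeneous. Then
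\[
\End(Y_1)\psi=\End(Y_1)\End(X_1)\psi=X_1\ot Y_1,
\]
so $\psi$ is an invertible matrix. Any other homogeneous element of $\Sigma$ is $b\psi$ for some homogeneous $b\in\End(X_1)$. For homogeneous $a$ we get $ab\psi=a'b\psi=(-1)^{|a||b|}ba\psi$. So $b$ supercommutes with $\End(X_1)$ and is a scalar, which proves the claim.

Thus $T^+=M\ot T'$ with $M\in X_1\ot Y_1$, and both factors are in $\cS$ by (S3). The leg $Y$ and this factorization are found by linear algebra of bounded size. We replace $T$ by $T'$ and a new vertex $M$ of degree two.

Each step removes a leg of size $s$ from the current vector and uses a bounded number of field operations. In the odd case the added $S$-edges form paths, which have value $1$, and cycles, which have value $1+\zeta'$ for a fourth root of unity $\zeta'$. Changing the sign of one $\zeta$ on a cycle changes the sign of $\zeta'$. So we can make all these values nonzero and divide by them.

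Now the edges of the types $X_1$ form cycles of vertices of degree two, and paths between end vertices. We contract them by multiplying matrices. The result is a network over $\cS$ of bounded degree and polynomial bit size, with edge types from a fixed finite subset of $\cY_{<s}$.
\end{proof}

\begin{lemma}\label{lem:steprest}
If $\cY_s$ is easy, then so is the set of all types of size at most $s$.
\end{lemma}
\begin{proof}
Let $X$ have size $s$ and not be a wire type. Suppose first that its core is not minimal, and let $\cA$ be an admissible subalgebra strictly between $\C1$ and $\cC_X$. If $\cA$ is a factor, we split the edges of type $X$. By \eqref{eq:split} the new types are in $\cY_{<s}$. Otherwise the center of $\cA$ is a nontrivial measurement. Its outcomes inherit the modes of $X$, so they are in $\cY_{<s}$, and $X$ is covered by Lemma \ref{lem:sum}.

It remains to treat Pauli types. Let $E_i$ be the one-dimensional outcomes on the core. The multiplication $\cC_X\ot\Cl(W)\to\End(X)$ is a multiple of a unitary and lies in $\cS$. So the subspaces $E_i\Cl(W)$ are the outcomes of a measurement on $X\ot X^\vee$. Each has dimension $2^w$ and is invariant under the $2w$ modes of $X\ot X^\vee$, so it has size one. Hence $X\ot X^\vee$ is covered by Lemma \ref{lem:sum}. We now turn every edge of a Pauli type into an edge of such a doubled type.

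Suppose an edge joins a leg $X$ at $u$ to a leg $X^\vee$ at $v$. Tensor the vectors at both $u$ and $v$ with $\beta^*$, and join the new leg $X^\vee$ at $u$ to the new leg $X$ at $v$. This doubles the edge, and leaves a spare leg $X$ at $u$ and a spare leg $X^\vee$ at $v$. If we join all spare legs in dual pairs, in any way, the added edges form closed circles. By inserting $P$ once on a circle where necessary, we give each circle the value $\dim X$. So the value of the network changes by a known nonzero factor.

Choose one type from each dual pair of Pauli types in use. The \emph{charge} of a vertex records, for each chosen $X$, its number of spare legs $X$ minus its number of spare legs $X^\vee$. The charges come from a fixed finite set of integer vectors, and their sum is zero. By Dickson's lemma there are only finitely many minimal nonempty multisets of charges with sum zero. So in polynomial time we can partition the vertices into groups of bounded size and total charge zero. Join the spare legs within each group, and contract these new edges, so that the group becomes a single vertex. The degree stays bounded, and only doubled Pauli edges remain. Lemma \ref{lem:sum} finishes the proof.
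\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (i) fails, then $Z(\F)$ is \#P-hard by \eqref{eq:hard}.

Suppose (i) holds. On a tensor product of types of size one, the modes generate all endomorphisms. By Lemma \ref{lem:gauss}, all nonzero vectors of $\cS$ in such spaces are Gaussian, including the vectors $\beta^*$. So the types of size one are easy by Lemma \ref{lem:pf}. Sizes are positive integers. By Lemmas \ref{lem:stepwire} and \ref{lem:steprest} and induction, the types of size at most $s$ are easy for every $s$. Taking $s=s(V)\le k^2$ shows that $Z(\F)$ is solvable in polynomial time. The number of stages is bounded in terms of $k$, and each stage is a polynomial-time reduction to the previous one.

If (i) holds and $g$ is as in (ii), then $\log g$ lies in $\g(X\ot Y)$ and commutes with $P\ot1$. By Lemma \ref{lem:even}, $g$ is a tensor product. So (i) implies (ii).

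Finally suppose that (i) fails for $M$, with rows $x$ and $y$, and let $B=MM^T$. Let $J'$ be the connected component of $x$ in the support graph of $B$. It contains $y$. For large $m$, the restriction of $B^m$ to $J'$ has positive entries and rank at least two. By (S4), the diagonal operator whose entries are those of $B^mu_x$ lies in $\cS$. Its range is the span of $J'$, which is therefore a type. On the tensor square of this type, the diagonal operator with entries $(B^m)_{ij}$ lies in $\cS$. It is positive definite and commutes with $P\ot1$, but it is not a tensor product. So (ii) fails.
\end{proof}

\end{document}
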